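\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,hyperref}
\usepackage[linesnumbered,boxed,ruled,vlined]{algorithm2e}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\F}{\mathcal{F}}
\newcommand{\event}{\mathcal{E}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\poly}{\operatorname{poly}}

\title{Local Computation of Hypergraph Maximal Independent Sets\\ with $\poly(\Delta)\log n$ Probes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A local computation algorithm (LCA) for maximal independent set (MIS) must tell whether a given vertex belongs to one fixed MIS while reading only a small part of the input. For graphs with $n$ vertices and maximum degree $\Delta$, the first LCAs needed a number of probes exponential in $\Delta$. After a series of improvements, Ghaffari [FOCS 2022] reached $\poly(\Delta)\log n$. For hypergraphs, to our knowledge, no bound of the form $\poly(\Delta,\log n)$ was known even when all edges have at most three vertices, and the generic simulations of the greedy algorithm are exponential in $\Delta$.

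We give an LCA with $\poly(\Delta)\log n$ probes for hypergraphs of any fixed rank. It computes exactly the greedy MIS for a random order, and its expected number of probes is $\poly(\Delta)$ at every vertex. The same bounds follow for minimal set covers of bounded frequency and for maximal $F$-free subgraphs, where $F$ is any fixed connected graph.
\end{abstract}

\section{Introduction}
A set of vertices in a hypergraph $H=(V,E)$ is \emph{independent} if it contains no edge. It is a \emph{maximal independent set} (MIS) if no vertex can be added to it without losing independence. The \emph{rank} of $H$ is the largest size of an edge, and the \emph{degree} of a vertex is the number of edges containing it. We study this problem in the model of local computation algorithms (LCAs) \cite{RTVX,ARVX}. An LCA receives a vertex $v$, makes a few probes to $H$, and reports whether $v$ is in the solution. Different queries share only a random string, yet all the answers must describe the same MIS.

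Hypergraph MIS captures maximality under constraints on more than two objects. The complement of an MIS is a minimal hitting set, or dually a minimal set cover, and a maximal triangle-free subgraph is an MIS in a hypergraph of rank three. The problem has long been studied in the parallel setting \cite{KUW,BL,Kelsen,Harris} and more recently in the distributed setting \cite{KNPR,BBKO}. In both, many of the techniques developed for graphs fail or become much less efficient.

For graphs, local computation of an MIS is well developed. Nguyen and Onak \cite{NO} simulated the random greedy algorithm with $2^{O(\Delta)}$ expected probes, where $\Delta$ is the maximum degree. Yoshida, Yamamoto and Ito \cite{YYI} proved a polynomial bound for a \emph{random} query vertex; see \cite{DMMR} for recent work on a fixed query vertex in a tree. For guarantees that cover all vertices, the dependence on $\Delta$ fell from $\Delta^{O(\Delta\log\Delta)}$ \cite{RTVX,ARVX} to $2^{O(\Delta)}$ \cite{RV}, $\Delta^{O(\log^2\Delta)}$ \cite{LRY}, $\Delta^{O(\log\Delta)}$ \cite{Gha16} and $\Delta^{O(\log\log\Delta)}$ \cite{GU}. Finally, Ghaffari \cite{Gha22} obtained $\poly(\Delta)\log n$ probes, which answered a question attributed to Rubinfeld.

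The subexponential bounds for all vertices rest on distributed algorithms specific to graphs. What carries over to hypergraphs is the generic simulation of a greedy algorithm. For fixed rank, it takes $2^{O(\Delta)}\poly(\log n)$ probes with a random order \cite{RV}, or $2^{\poly(\Delta)}\log^* n$ probes with an order derived from a coloring \cite{EMR}. As far as we know, the existence of an LCA with $\poly(\Delta,\log n)$ probes was open for every rank $r\ge3$.

\subsection{Our contribution}
We answer this question affirmatively for every fixed rank. The set we compute is the following one.

\begin{definition}
Let $\pi:V\to(0,1]$ assign distinct labels to the vertices. Scan the vertices by increasing label, and accept each vertex that forms an independent set together with the vertices accepted before it. The set $M_\pi$ of accepted vertices is the \emph{greedy MIS}.
\end{definition}

A \emph{probe} at a vertex returns the list of edges containing it. Counting single adjacency-list entries instead would only cost a factor $O(r\Delta)$.

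\begin{theorem}\label{main}
For every $r\ge2$ there is a constant $\alpha$ such that the following holds for all $\Delta\ge2$. There is an algorithm that, given a vertex $v$ of a hypergraph of rank at most $r$ and maximum degree at most $\Delta$, and access to the labels $\pi$, always decides correctly whether $v\in M_\pi$. If the labels are independent and uniform, then for every $v$ and every $k\ge1$,
\[
\Pr\big[\text{the algorithm makes more than }\Delta^{\alpha}k\text{ probes}\big]\le 2^{-k}.
\]
In particular, the expected number of probes is $O(\Delta^\alpha)$ at every vertex.
\end{theorem}

Since the tail is exponential, we can bound all queries at once and use a short random string.

\begin{corollary}\label{lca}
For every fixed $r$, MIS in $n$-vertex hypergraphs of rank at most $r$ and maximum degree at most $\Delta$ has an LCA with $\poly(\Delta)\log n$ probes per query and $\poly(\Delta)\log^2 n$ shared random bits. With probability at least $1-1/n$, it answers all queries according to one MIS.
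\end{corollary}

\begin{corollary}\label{apps}
The bounds of Corollary~\ref{lca} also hold for the following problems.
\begin{enumerate}[(i)]
\item Minimal set cover with $n$ sets of size at most $\Delta$, where each element lies in at most $r$ sets and $r$ is fixed.
\item Finding a maximal set of edges, or of vertices, that contains no copy of a fixed connected graph $F$, in an $n$-vertex graph of maximum degree $\Delta$.
\end{enumerate}
\end{corollary}

The exponent $\alpha$ is large and grows quickly with $r$. We have not optimized it, and we leave open whether $\poly(\Delta,r,\log n)$ probes suffice when the rank is unbounded.

\subsection{Technical overview}
Think of labels as arrival times. In a graph, a vertex that is still undominated at time $s$ has roughly $1/s$ undominated neighbors at most \cite{BFS,ACGMW}. So among its neighbors that arrive by a later time $t$, only about $t/s$ survive until time $s$. This suggests discarding neighbors in stages. If a question about time $s$ costs $(s\Delta)^\alpha$ for a large $\alpha$, then a question about time $t$ can afford $\poly(t/s)$ of them. Ghaffari \cite{Gha22} uses this kind of amortization, and enforces the bound on the fan-out by letting overloaded vertices sleep.

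Hypergraphs bring two difficulties. First, an edge can become harmless although each of its vertices survives, because two of them can no longer be accepted \emph{together}. Our recursion therefore asks about small sets of vertices, and keeps only the inclusion-minimal constraints, as in \cite{BL}. Second, accepting a vertex shrinks edges and creates new conflicts, and the resulting degrees have heavier tails than in graphs. We leave the greedy process unchanged and show that large degrees do little harm. This is delicate because the recursion is steered by the same labels that determine the degrees, so it might be drawn to the exceptional places.

The analysis has two ingredients. The first is a degree reduction lemma for hypergraphs (Lemma~\ref{reduction}): the probability that $g$ well-separated vertices all retain a large degree $D$ is at most $2^{-gD^{\Omega(1)}}$, provided the earlier degrees around them were at most $D^2$. Its proof moves vertices to earlier positions in a way that has a predictable effect on the greedy MIS. Related reordering arguments for graphs appear in \cite{YYI,CHK,CZ}. We combine the moves with an encoding in the style of \cite{Razborov,ALWZ} and an induction on the sizes of constraints, as in \cite{Kelsen,Harris}. We apply the lemma to a nested family of residual graphs at dyadic times, a device also used for dynamic MIS \cite{CZ,BDHSS}.

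The second ingredient controls the steering. We measure how many bits are needed to describe a set of vertices by walking from the query vertex in the residual graphs. By a union bound, a set with a short description meets few exceptional places. We then prove by induction that \emph{every subset} of the vertices visited at a given stage has a short description. Few exceptional places give short descriptions at the next stage, which closes the induction. This refines the usual union bound over connected sets \cite{Beck,RV}, which would charge about $\log\Delta$ bits for every step.

\section{Preliminaries}
Throughout, $r\ge2$ is fixed, all constants may depend on $r$, and logarithms are to base two. Edges are nonempty. The \emph{neighbor graph} $\Gamma$ joins two vertices if they share an edge. Its degrees are less than $d=r\Delta$. Write
\[
M=M_\pi,\qquad V(s,t]=\{x\mid s<\pi(x)\le t\},\qquad M_s=M\cap V(0,s].
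\]
A set $X$ is \emph{$s$-free} if $M_s\cup X$ is independent. An \emph{$s$-circuit} is a minimal subset of $V(s,1]$ that is not $s$-free. For $s<t$, the graph $G(s,t)$ on $V$ joins two vertices if they lie in a common $s$-circuit contained in $V(s,t]$.

\begin{lemma}\label{basic}
\begin{enumerate}[(a)]
\item If $\pi(x)\le s$, then $x\in M$ if and only if $\{x\}$ is $s$-free.
\item Every $s$-circuit equals $e\setminus M_s$ for some edge $e$. In particular, it is a clique of $\Gamma$.
\item If $s'\le s<t\le t'$, then $G(s,t)\subseteq G(s',t')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from the greedy rule. For (b), if $f$ is an $s$-circuit, then $M_s\cup f$ contains an edge $e$, and $e\setminus M_s=f$ by minimality. For (c), let $f\subseteq V(s,t]$ be an $s$-circuit. The set $f\cup(M_s\setminus M_{s'})\subseteq V(s',t']$ contains an $s'$-circuit $f'$. Then $f\cap f'$ is not $s$-free, so $f\subseteq f'$.
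\end{proof}

The \emph{$(s,t)$-view} reveals all labels outside $(s,t]$, and hence the set $V(s,t]$. It determines $G(s',t')$ for all $s'\le s$ and $t'\ge t$. Given this view, the labels of $V(s,t]$ are independent and uniform in $(s,t]$. During that interval, the process is the greedy process on the hypergraph whose vertex set is $V(s,t]$ and whose edges are the $s$-circuits in this set. The neighbor graph of that hypergraph is $G(s,t)$.

The next lemma is our main probabilistic tool. It is proved in Appendix~\ref{app-reduction}. Put
\[
\rho=2r+1,\qquad A=8r^3 .
\]

\begin{lemma}[degree reduction]\label{reduction}
There is a constant $m_0$ such that the following holds for every integer $m\ge m_0$ and every hypergraph of rank at most $r$ with independent uniform labels. Let $Z$ be a set of vertices at pairwise distance more than $\rho$ in the neighbor graph. Suppose that, in the neighbor graph, all vertices within distance $\rho$ of $Z$ have degree at most $m^{2A}$. Then, for $\theta=1/(m+1)$,
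\[
\Pr\big[\deg_{G(\theta,1)}(z)>m^A\text{ for all }z\in Z\big]\le 2^{-m^2|Z|}.
\]
\end{lemma}

We now fix the remaining parameters. Let $a=(8\rho+1)(2A+5)$ and $\delta=1/(2a+4)$. Let $u_0\ge8$ be a power of two, large enough that $2^{u_0}\ge m_0$ and
\begin{equation}\label{constants}
a\sum_{u\ge u_0}u2^{-u}\le\tfrac12,\qquad
4^u-2au^2\ge 2u2^u,\qquad
4a\big(1+(a+2)u\big)\le 2^u ,
\end{equation}
where the last two inequalities hold for all $u\ge u_0$. Finally, let $\varepsilon=2^{-2^{u_0}}$. All these parameters depend only on $r$.

\section{The Main Algorithm}
This section presents the algorithm and proves Theorem~\ref{main}.

\subsection{Data structure}
Let $t_{-1}=0$, and let $t_0$ be the largest power of two not exceeding $(11d)^{-2}$. Split every interval $(2^{q-1},2^q]$ between $t_0$ and $1$ into $1/\varepsilon$ equal parts. This gives times $t_0<t_1<\dots<t_L=1$ with $L=O(\log d)$. The $i$th \emph{window} is $W_i=V(t_{i-1},t_i]$, for $0\le i\le L$. For $i\ge1$, let $\eta(i)$ be the integer with $(t_{i-1},t_i]\subseteq(2^{\eta(i)-1},2^{\eta(i)}]$.

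A pair $(X,i)$ is \emph{admissible} if $X\subseteq V(t_{i-1},1]$ is a $t_{i-1}$-free set with $1\le|X|\le r$. For such a pair and $0\le j\le i$, let $\F_j(X,i)$ be the family of minimal sets
\[
Y\subseteq V(t_{j-1},t_i]\setminus X\quad\text{such that $Y$ is $t_{j-1}$-free and $X\cup Y$ is not $t_{j-1}$-free.}
\]
These are the threats to $X$ that remain at the start of window $j$ and could be realized by the end of window $i$. For each $Y\in\F_j(X,i)$, the pair $(Y,j)$ is admissible. Members of $\F_i(X,i)$ lie in $W_i$.

The algorithm stores these lists and a table of the answers to its calls, so that no call is executed twice. Nothing is kept between queries.

\subsection{Query algorithm}
For an admissible pair $(X,i)$, the procedure $\textsf{Threats}(X,i)$ computes $\F_i(X,i)$, and $\textsf{Free}(X,i)$ decides whether $X$ is $t_i$-free. For $x\in W_i$ with $(\{x\},i)$ admissible, $\textsf{Member}(x)$ decides whether $x\in M$.

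\begin{algorithm}[h]
\caption{\textsf{Threats}$(X,i)$}
probe the vertices of $X$ and their neighbors in $\Gamma$\;
$\F\leftarrow$ the minimal sets among the independent sets $e\setminus X\subseteq V(0,t_i]$, where $e$ ranges over the edges meeting $X$\;
\For{$j=0,1,\dots,i-1$}{
$\F\leftarrow$ the minimal sets in $\{Y\setminus W_j\mid Y\in\F,\ \textsf{Free}(Y,j)\text{ is true}\}$\;
}
\Return $\F$\;
\end{algorithm}

\begin{algorithm}[h]
\caption{\textsf{Free}$(X,i)$}
\For{$Y\in\textsf{Threats}(X,i)$}{
\lIf{$\textsf{Member}(y)$ is true for all $y\in Y$}{\Return false}
}
\Return true\;
\end{algorithm}

\begin{algorithm}[h]
\caption{\textsf{Member}$(x)$, where $x\in W_i$}
\For{$Y\in\textsf{Threats}(\{x\},i)$ whose labels are all smaller than $\pi(x)$}{
\lIf{$\textsf{Member}(y)$ is true for all $y\in Y$}{\Return false}
}
\Return true\;
\end{algorithm}

The main routine, on a query $v\in W_h$, answers no if $\{v\}$ is an edge. Otherwise it calls $\textsf{Free}(\{v\},j)$ for $j=0,\dots,h-1$ in turn, and answers no as soon as one call returns false. If none does, it returns $\textsf{Member}(v)$.

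\subsection{Correctness}

\begin{lemma}\label{lists}
Let $(X,i)$ be admissible. Line 2 of \textsf{Threats} computes $\F_0(X,i)$. For $j<i$, the family $\F_{j+1}(X,i)$ consists of the minimal sets in $\{Y\setminus W_j\mid Y\in\F_j(X,i),\ Y\text{ is $t_j$-free}\}$.
\end{lemma}
\begin{proof}
If $Y$ is independent and $X\cup Y$ contains an edge $e$, then $e$ meets $X$ and $e\setminus X\subseteq Y$. This gives the first statement.

For the second, let $Y\in\F_j(X,i)$ be $t_j$-free. By Lemma~\ref{basic}(a), $Y\cap W_j\subseteq M$. So $Y\setminus W_j$ is $t_j$-free while its union with $X$ is not, and therefore it contains a member of $\F_{j+1}(X,i)$.

Conversely, let $Y'\in\F_{j+1}(X,i)$. The set $Y'\cup(M\cap W_j)$ is disjoint from $X$ and is $t_{j-1}$-free, while its union with $X$ is not. So it contains some $Y\in\F_j(X,i)$. This $Y$ is $t_j$-free, and $Y\setminus W_j\subseteq Y'$. Equality holds by the minimality of $Y'$.
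\end{proof}

\begin{lemma}
The algorithm terminates and decides correctly whether $v\in M$.
\end{lemma}
\begin{proof}
All calls have admissible arguments. Each recursive call either lowers the window index, or passes from \textsf{Free} to \textsf{Member} in the same window, or passes from \textsf{Member} to \textsf{Member} with a smaller label. So the recursion ends, and we may use induction along it. Lemma~\ref{lists} shows that \textsf{Threats} is correct.

The set $Y_0=(M\cap W_i)\setminus X$ is $t_{i-1}$-free, and $X$ is $t_i$-free exactly when $X\cup Y_0$ is $t_{i-1}$-free. This fails exactly when $Y_0$ contains a member of $\F_i(X,i)$, so \textsf{Free} is correct. The same argument applies to $\textsf{Member}(x)$, with $Y_0$ the set of vertices of $M\cap W_i$ that precede $x$. Finally, a vertex of $M$ is $s$-free for every $s$, so the early rejections of the main routine are correct.
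\end{proof}

\subsection{Running time analysis}
Fix the query vertex $v$ and an integer $k\ge1$. A vertex is \emph{visited} if it is $v$ or occurs in the argument of a call. The algorithm probes, and reads the labels of, only visited vertices and their neighbors. Each argument is $\{v\}$ or a subset of an edge, and each list has at most $d$ members. Hence the number of probes and of other elementary operations, including table accesses, is $d^{O(1)}$ per visited vertex. It suffices to prove the following.

\begin{lemma}\label{visited}
With probability at least $1-O(\log^2 d)\,2^{-k}$, at most $d^{O(1)}k$ vertices are visited.
\end{lemma}

The proof has five steps. We record the shape of the recursion, define descriptions, group the vertices of large degree into clusters, define a good event, and carry out an induction that is deterministic on that event.

\subsubsection*{The shape of the recursion}
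The calls $\textsf{Free}(X,i)$, and $\textsf{Member}(x)$ with $x\in W_i$, have \emph{level} $i$. We regard \textsf{Threats} as part of the call that runs it, and give the main routine level $L$. A call has \emph{type} $(i,h)$ if its level is $i$ and its caller has level $h$. Then $i\le h$, and its argument lies in $V(t_{i-1},t_h]$. Let $S_{i,h}$ be the union of the arguments of all calls of type $(i,h)$.

\begin{lemma}\label{shape}
Suppose a call of type $(i,h)$ with argument $X$ makes a call of level $j$. Then every vertex in the new argument is adjacent in $G(t_{j-1},t_h)$ to a vertex of $X$.
\end{lemma}
\begin{proof}
The new argument is contained in some $Y\in\F_j(X,i)$. The set $X\cup Y\subseteq V(t_{j-1},t_h]$ contains a $t_{j-1}$-circuit. This circuit meets $X$ because $Y$ is $t_{j-1}$-free, and it contains $Y$ because $Y$ is minimal.
\end{proof}

\subsubsection*{Descriptions}
For integers $p<q\le0$, write $G[p,q]=G(2^p,2^q)$. A \emph{$(p,q)$-description} is a finite rooted ordered tree whose nodes are named by vertices, with repetitions allowed and with the root named $v$. Each tree edge, from a parent $x$ to a child $y$, carries integers $p'\le p$ and $q'\in[q,0]$ such that $xy$ is an edge of $G[p',q']$. This tree edge has cost
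\[
\log\deg_{G[p',q']}(x)+5(q'-p').
\]
Let $c_{p,q}(P)$ be the least total cost of a $(p,q)$-description in which all vertices of $P$ occur, or $\infty$ if there is none. Define
\[
\kappa_{p,q}(P)=\sup_{p'\le p}\frac{c_{p',q}(P)}{q-p'} .
\]

\begin{lemma}\label{cost}
\begin{enumerate}[(a)]
\item The function $\kappa_{p,q}$ is monotone and subadditive, $\kappa_{p,q}(\{v\})=0$, and $\kappa_{p,q}(P)\ge5(|P|-1)$.
\item If $p\le p'$ and $q\le q'$, then $\kappa_{p,q}(P)\le(1+q'-q)\,\kappa_{p',q'}(P)$.
\item The function $c_{p,q}$ is determined by the $(2^p,2^q)$-view, and $\sum_{P\subseteq V}2^{-c_{p,q}(P)}\le4$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), descriptions can be glued at their roots, and each tree edge of a $(p,q)$-description costs at least $5(q-p)$. For (b), if $p''\le p$, then
\[
c_{p'',q}(P)\le c_{p'',q'}(P)\le(q'-p'')\,\kappa_{p',q'}(P),\qquad q'-p''\le(1+q'-q)(q-p'').
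\]
For (c), the view determines all graphs that a description may use. Given a parent, the sum of $2^{-\mathrm{cost}}$ over all choices of $p'$, $q'$ and the child is at most $\sum_{p'\le p,\,q'\ge q}32^{-(q'-p')}<1/16$. There are at most $4^b$ ordered trees with $b$ edges, and a description with $b$ edges covers at most $2^{b+1}$ sets $P$. So the sum is at most $\sum_{b\ge0}4^b2^{b+1}16^{-b}=4$.
\end{proof}

\subsubsection*{Clusters}
Fix an integer $q\le0$, and write $G_w=G[q-w,q]$ for $w\ge1$. These graphs increase with $w$. The numbers $2u_0,4u_0,8u_0,\dots$ are called \emph{scales}. For a scale $u$, a vertex is \emph{$u$-heavy} if its degree in $G_u$ exceeds $2^{Au}$. This can happen only if $2^{Au}<d$.

Let $\sigma(x)$ be the largest scale at which $x$ is heavy, or $u_0$ if there is none. Let $\tau(x)$ be the largest scale $u$ for which some $u$-heavy vertex lies within distance $\rho$ of $x$ in $G_u$, or $u_0$ if there is none. A \emph{$u$-center} is a $u$-heavy vertex $z$ with $\tau(z)=u$. For $B\subseteq V$, let $N_w[B]$ consist of $B$ and its neighbors in $G_w$.

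\begin{lemma}\label{clusters}
The set $V$ can be partitioned into \emph{clusters}, each with a \emph{class} $\cl(B)\in\{u_0,2u_0,4u_0,\dots\}$ satisfying $2^{\cl(B)}\le2^{u_0}d$, so that the following hold.
\begin{enumerate}[(a)]
\item Clusters of class $u_0$ are singletons. Each cluster of class $u>u_0$ has an associated $u$-center, and the centers of distinct clusters of class $u$ are at distance more than $\rho$ in $G_{2u}$.
\item $|N_w[B]|\le2^{a\max(\cl(B),w)}$ for all $w\ge1$.
\item Suppose $P$ meets $B$, and $y$ belongs to $N_w[B]$ or is the center of $B$. Then for all $p<q$,
\[
\kappa_{p,q}(P\cup\{y\})\le\kappa_{p,q}(P)+a\max(\cl(B),w).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The smallest scale that is at least $w$ and exceeds $\sigma(x)$ is at most $2\max(w,\sigma(x))$. Therefore
\begin{equation}\label{degree}
\deg_{G_w}(x)\le2^{2A\max(w,\sigma(x))}.
\end{equation}
If $x\in P$ and $xy\in G_w$, we can extend a $(q-w',q)$-description of $P$ by a tree edge that uses $G_{\max(w,w')}$. By \eqref{degree}, this edge costs at most $(2A+5)\max(w,w',\sigma(x))$. Dividing by $w'$ gives
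\begin{equation}\label{step}
\kappa_{p,q}(P\cup\{y\})\le\kappa_{p,q}(P)+(2A+5)\max(w,\sigma(x)).
\end{equation}
A \emph{step of length $w$} is an edge of $G_w$ both of whose endpoints have $\sigma\le w$.

For each scale $u$, choose a maximal set of $u$-centers at pairwise distance more than $\rho$ in $G_{2u}$. Every vertex with $\sigma(x)=u_0$ forms its own cluster of class $u_0$. From any other vertex $x=z_0$, walk as follows. Given $z_i$, let $u_{i+1}=\tau(z_i)$, and follow a path with at most $\rho$ edges in $G_{u_{i+1}}$ to a $u_{i+1}$-heavy vertex $z_{i+1}$. By the definition of $\tau(z_i)$, no vertex of this path is heavy at a larger scale. So the path consists of steps of length $u_{i+1}$.

We have $\tau(z_{i+1})\ge u_{i+1}$, and we stop at the first equality. The scales increase strictly until then, so we end at a $u$-center for some $u\ge\sigma(x)$. From there, follow at most $\rho$ edges of $G_{2u}$ to a chosen $u$-center $z$. These edges are steps of length $2u$. Put $x$ in the cluster associated with $z$, and give that cluster class $u$. This proves (a).

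The walk from $x$ to $z$ has total length at most $\rho(u+u/2+\cdots)+2\rho u\le4\rho u$. There are $2^\ell$ sequences of positive integers with sum at most $\ell$. By \eqref{degree}, at most $2^{(2A+1)\ell}$ walks of total length at most $\ell$ start at $z$. Thus $|B|\le2^{4\rho(2A+1)u}$. Since $\sigma\le\cl(B)$ on $B$, one more use of \eqref{degree} gives (b). Any vertex of $B$ is joined to any other, and to the center, by a walk of total length at most $8\rho u$. Applying \eqref{step} along this walk, and to one further edge of $G_w$ if needed, gives (c).
\end{proof}

\subsubsection*{The good event}
Let $\event$ be the event that the following three statements hold.
\begin{enumerate}[(E1)]
\item For all $i\ge1$ and $P\subseteq W_i$, we have $2^{u_0}|P|\le c_{\eta(i)-1,\eta(i)}(P)+k$.
\item For all $q\in[\eta(1),0]$, all scales $u$, and all sets $Z$ of $u$-centers at pairwise distance more than $\rho$ in $G_{2u}$, we have $4^u|Z|\le c_{q-2u,q}(Z)+k$.
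\item If a connected set in $\Gamma$ contains $v$ and has at least $k$ vertices, then fewer than half of its vertices lie in $W_0$.
\end{enumerate}

\begin{lemma}\label{good}
$\Pr[\event]\ge1-O(\log^2d)\,2^{-k}$.
\end{lemma}
\begin{proof}
For (E1), fix $i$, put $q=\eta(i)$, and condition on the $(2^{q-1},2^q)$-view. A fixed set $P$ lies in $W_i$ with probability at most $\varepsilon^{|P|}=2^{-2^{u_0}|P|}$. If $P$ violates the inequality, this is less than $2^{-k-c_{q-1,q}(P)}$. By Lemma~\ref{cost}(c), these probabilities sum to at most $4\cdot2^{-k}$.

For (E2), fix $q$ and $u$, and condition on the $(2^{q-2u},2^q)$-view, which determines $G_{2u}$ and $c_{q-2u,q}$. We need only consider sets $Z\subseteq V(2^{q-2u},2^q]$ that are separated as stated and have no $2u$-heavy vertex within distance $\rho$ in $G_{2u}$. Rescale the hidden interval to $(0,1]$. The time $2^{q-u}$ becomes $1/(2^u+1)$. By Lemma~\ref{reduction} with $m=2^u$, all vertices of $Z$ are $u$-heavy with probability at most $2^{-4^u|Z|}$. Summing over the sets that violate the inequality again gives at most $4\cdot2^{-k}$. There are $O(\log d)$ windows and $O(\log^2d)$ pairs $(q,u)$ for which centers can exist.

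For (E3), at most $(\mathrm{e}d)^b$ connected sets of size $b$ contain $v$. Each has at least half of its vertices in $W_0$ with probability at most $2^bt_0^{b/2}\le(2/(11d))^b$. The sum over $b\ge k$ is at most $\sum_{b\ge k}2^{-b}=2^{1-k}$.
\end{proof}

From now on we assume $\event$, and $q$ always lies in $[\eta(1),0]$.

\begin{lemma}\label{few}
Suppose $P$ meets $g$ clusters of class $u$ in the partition for $q$. Then $g2^u\le\kappa_{p,q}(P)+k$ in each of the following cases:
\begin{enumerate}[(a)]
\item $u>u_0$ and $p\ge q-2u$;
\item $u=u_0$, $P\subseteq W_i$, and $(p,q)=(\eta(i)-1,\eta(i))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Case (b) follows from (E1). In case (a), let $Z$ consist of the centers of these clusters. Lemma~\ref{clusters}(c) gives $\kappa_{p,q}(Z)\le\kappa_{p,q}(P)+gau$. By (E2),
\[
4^ug\le2u\big(\kappa_{p,q}(P)+gau\big)+k .
\]
The claim follows from the second inequality in \eqref{constants}.
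\end{proof}

\subsubsection*{Cheap sets}
Let $N_0=k(2^{u_0}d)^{a+2}$, and for $N>0$ put
\[
f_N(g)=(g+k)^{1-\delta}N^\delta .
\]
A set $S$ is \emph{$N$-cheap for $(p,q)$} if $\kappa_{p,q}(P)\le f_N(|P|)$ for every $P\subseteq S$. Note that $f_N(g)\ge k$ whenever $N\ge N_0$.

\begin{lemma}\label{facts}
Let $N\ge N_0$.
\begin{enumerate}[(a)]
\item An $N$-cheap set has at most $N$ vertices.
\item If $u$ is the class of a cluster and $g2^u\le8f_N(g)$, then $g2^{(a+2)u}\le N$.
\item If $1\le g\le N$, then $g\big(1+\log(N/g)\big)\le2f_N(g)/\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
If a cheap set had size $g>N\ge k$, Lemma~\ref{cost}(a) would give $5(g-1)\le f_N(g)\le2g$, which is impossible for $g\ge2$. In (b), the case $g\le k$ follows from the choice of $N_0$. If $g>k$, then $f_N(g)\le2g(N/g)^\delta$, so $(N/g)^\delta\ge2^{u-4}\ge2^{u/2}$. Now use $1/(2\delta)=a+2$. Part (c) follows from $1+\log x\le2x^\delta/\delta$ for $x\ge1$.
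\end{proof}

We will twice use the following consequence of \eqref{constants}. If $g_u2^{(a+2)u}\le\Phi$ for all $u$ in some set of classes, then, summing over that set,
\begin{equation}\label{tail}
\sum_{u>z}u\,g_u2^{au}\le\Phi\,2^{-z}\qquad\text{for every real }z\ge0 .
\end{equation}

The next two lemmas show that cheapness survives the two kinds of moves made by the recursion.

\begin{lemma}\label{neighbors}
There is a constant $c_1\ge1$ with the following property. If $N\ge N_0$ and $S$ is $N$-cheap for $(p,q)$, then the set $S'$ of neighbors of $S$ in $G[p,q]$ is $c_1^{q-p}N$-cheap for $(p,q)$.
\end{lemma}
\begin{proof}
Put $\kappa=\kappa_{p,q}$ and $w=\max(q-p,u_0)$. For a class $u>w$, let $g_u$ be the number of clusters of class $u$ that meet $S$. Apply Lemma~\ref{few}(a) to one vertex of $S$ from each of them. This gives $g_u2^u\le2f_N(g_u)$, and hence $g_u2^{(a+2)u}\le N$. By Lemmas~\ref{clusters}(b) and~\ref{facts}(a),
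\[
|S'|\le N2^{aw}+\sum_{u>w}g_u2^{au}\le N',\qquad\text{where }N'=2^{aw+1}N .
\]
Let $P\subseteq S'$ have size $g\ge1$. For each $y\in P$, choose a neighbor in $S$, and let $B_y$ be the cluster of that neighbor. A cluster of class $u>w$ occurs as $B_y$ at most $2^{au}$ times. Start from the chosen neighbors and add the vertices of $P$ one at a time. By Lemma~\ref{clusters}(c) and \eqref{tail}, for every $z\ge w$,
\[
\kappa(P)\le f_N(g)+a\sum_{y\in P}\max(\cl(B_y),w)\le f_N(g)+a\big(gz+N2^{-z}\big).
\]
Take $z=w+\log(N'/g)$. Then $N2^{-z}\le g$ and $z+1\le2w(1+\log(N'/g))$. Lemma~\ref{facts}(c) gives $\kappa(P)\le(1+4aw/\delta)f_{N'}(g)$. So $S'$ is $(1+4aw/\delta)^{1/\delta}2^{aw+1}N$-cheap, and $w\le u_0(q-p)$.
\end{proof}

\begin{lemma}\label{closure}
There is a constant $c_2\ge1$ with the following property. Let $i\ge1$, $q=\eta(i)$ and $N\ge N_0$, and let $R\subseteq W_i$ be $N$-cheap for $(q-1,q)$. Let $C$ be the set of vertices reachable from $R$ by paths of $G[q-1,q]$ inside $W_i$. Then $C$ is $c_2N$-cheap for $(q-1,q)$.
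\end{lemma}
\begin{proof}
Put $\kappa=\kappa_{q-1,q}$, and assume $R\ne\emptyset$. Let $g_u$ be the number of clusters of class $u$ that meet $C$, and let
\[
\Phi=\max_u g_u2^{(a+2)u}.
\]
Then $|C|\le\sum_ug_u2^{au}\le\Phi$. We first bound the cost of subsets of $C$ in terms of $\Phi$, and then use that bound to show $\Phi\le N$.

Call two clusters adjacent if an edge of $G_1=G[q-1,q]$ joins their intersections with $C$. Choose a spanning forest on the clusters meeting $C$, whose roots are the clusters meeting $R$. Let $P\subseteq C$ have size $g\ge1$. Let $\mathcal T$ be the union of the paths in this forest from the clusters meeting $P$ to their roots. For $B\in\mathcal T$, let $\mu_B$ be $|P\cap B|$ plus the number of children of $B$ in $\mathcal T$. Then
\[
1\le\mu_B\le|N_1[B]|\le2^{a\cl(B)},\qquad\sum_{B\in\mathcal T}(\mu_B-1)\le g .
\]

Build a set $P^*$ with $P\subseteq P^*\subseteq C$ as follows. Start with one vertex of $R$ from each of the at most $g$ roots of $\mathcal T$. Going down the forest, for every child $B'$ of a cluster $B$, add a vertex of $B'\cap C\cap N_1[B]$. Finally, add the vertices of $P$. By Lemma~\ref{clusters}(c),
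\begin{equation}\label{forest}
\kappa(P^*)\le f_N(g)+a\sum_{B\in\mathcal T}\cl(B)+a\sum_{B\in\mathcal T}\cl(B)(\mu_B-1).
\end{equation}
In particular, $\kappa(P^*)$ is finite. The set $P^*\subseteq W_i$ meets every cluster of $\mathcal T$. So Lemma~\ref{few} and \eqref{constants} give
\[
a\sum_{B\in\mathcal T}\cl(B)\le a\sum_{u\ge u_0}u2^{-u}\big(\kappa(P^*)+k\big)\le\tfrac12\big(\kappa(P^*)+k\big).
\]
By \eqref{tail}, the last sum in \eqref{forest} is at most $gz+\Phi2^{-z}$ for every $z\ge0$. Taking $z=\log(\Phi/g)$, rearranging, and using $k\le f_N(g)$, we get
\begin{equation}\label{subset}
\kappa(P)\le\kappa(P^*)\le3f_N(g)+2ag\big(1+\log(\Phi/g)\big).
\end{equation}

Now let $u$ attain the maximum in the definition of $\Phi$. Let $P$ contain one vertex of $C$ from each cluster of class $u$ that meets $C$. Then $g=g_u$ and $\log(\Phi/g)=(a+2)u$. By Lemma~\ref{few}, \eqref{subset} and \eqref{constants},
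\[
g2^u\le\kappa(P)+k\le4f_N(g)+2ag\big(1+(a+2)u\big)\le4f_N(g)+g2^{u-1}.
\]
Thus $g2^u\le8f_N(g)$, and Lemma~\ref{facts}(b) gives $\Phi\le N$. Substituting this into \eqref{subset} and using Lemma~\ref{facts}(c), we obtain $\kappa(P)\le(3+4a/\delta)f_N(|P|)$ for every $P\subseteq C$. Take $c_2=(3+4a/\delta)^{1/\delta}$.
\end{proof}

Choose a constant $\Lambda\ge1$ so large that $\gamma=2c_1^{2\delta}\Lambda^{-\delta}$ satisfies $\sum_{l\ge1}\gamma^l\le c_2^{-\delta}$. Define
\[
N_{i,h}=c_2N_0\Lambda^{2L-i-h}.
\]

\begin{lemma}\label{induction}
For all $1\le j\le i\le L$, the set $S_{j,i}$ is $N_{j,i}$-cheap for $(\eta(j)-1,\eta(i))$.
\end{lemma}
\begin{proof}
We use induction on decreasing $i+j$. Put $p=\eta(j)-1$. For each $h\le L$ with $h\ge i$ and $h>j$, let $R_h$ be the set of neighbors of $S_{i,h}$ in $G[p,\eta(h)]$. Let $R=\{v\}\cup\bigcup_hR_h$.

By induction and Lemma~\ref{cost}(b), $S_{i,h}$ is $N_{i,h}$-cheap for $(p,\eta(h))$. We have $\eta(h)-p\le2(h-j)$ and $1+\eta(h)-\eta(i)\le2^{h-j}$. So Lemmas~\ref{neighbors} and~\ref{cost}(b) give, for every $P\subseteq R_h$,
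\[
\kappa_{p,\eta(i)}(P)\le\big(2c_1^{2\delta}\big)^{h-j}f_{N_{i,h}}(|P|)=\gamma^{h-j}f_{N_{j,i}}(|P|).
\]
By subadditivity and the choice of $\Lambda$, the set $R$ is $(N_{j,i}/c_2)$-cheap for $(p,\eta(i))$.

A call of type $(j,i)$ is made by the main routine or by a call of type $(i,h)$ with $h\ge i$. Note that $G(t_{j-1},t_h)\subseteq G[p,\eta(h)]$. If $j<i$, Lemma~\ref{shape} gives $S_{j,i}\subseteq R$, and we are done.

If $j=i$, then $S_{i,i}\subseteq W_i$. The argument of a call of type $(i,i)$ lies in $R$ unless the caller also has type $(i,i)$. In that case, by Lemma~\ref{shape}, it is adjacent in $G[p,\eta(i)]$ to the argument of the caller. Hence every vertex of $S_{i,i}$ is reachable from $R\cap W_i$ inside $W_i$, and Lemma~\ref{closure} applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{visited}]
Assume $\event$. By Lemmas~\ref{induction} and~\ref{facts}(a), calls of level at least one involve at most $L^2c_2N_0\Lambda^{2L}=d^{O(1)}k$ vertices. Every other visited vertex is $v$, or a neighbor of one of these vertices, or a member of $W_0$. So at most $d^{O(1)}k$ visited vertices lie outside $W_0$. By Lemma~\ref{shape}, the visited set is connected in $\Gamma$. By (E3), it either has fewer than $k$ vertices or has more than half of them outside $W_0$. Lemma~\ref{good} completes the proof.
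\end{proof}

Theorem~\ref{main} follows by applying Lemma~\ref{visited} with $\lceil k\rceil+O(\log\log d)$ in place of $k$, since $d=\Delta^{O(1)}$. The corollaries are proved in Appendix~\ref{app-cor}.

\appendix
\section{Missing Proofs}

\subsection{Proof of Lemma~\ref{reduction}}\label{app-reduction}
Throughout this subsection, $m$ is sufficiently large in terms of $r$, distances are measured in the neighbor graph, and ``circuit'' means $\theta$-circuit. The \emph{outcome} is the pair $(J,U)=(M_\theta,V(\theta,1])$. It determines the circuits. We write $\Pr[J,U]$ for its probability. We use one external result and one fact about reordering.

\begin{lemma}[sunflower lemma \cite{ER}]
Any family of more than $s!\,(K-1)^s$ distinct sets of size $s$ contains $K$ sets all of whose pairwise intersections are equal.
\end{lemma}

\begin{lemma}\label{earlier}
Let $(J,U)$ be an outcome of positive probability.
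\begin{enumerate}[(a)]
\item If $S\subseteq U$ and $J\cup S$ is independent, then $\Pr[J\cup S,\,U\setminus S]\ge\theta^{|S|}\Pr[J,U]$.
\item If $D\subseteq J$, then, given the outcome $(J,U)$, all labels in $D$ are at most $\theta/2$ with probability at least $2^{-|D|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a labeling with outcome $(J,U)$, and a possibly empty set $S$ as in (a). Lower any labels in $J$, and give the vertices of $S$ arbitrary labels in $(0,\theta]$. We claim that the new outcome is $(J\cup S,U\setminus S)$. Use induction along the new order. A vertex of $J\cup S$ is accepted because this set is independent. Any other vertex with label at most $\theta$ was rejected because of an edge whose remaining vertices lie in $J$ and preceded it. They still precede it, so it is rejected again.

The event that the outcome is $(J,U)$ constrains the labels of $S$ only to exceed $\theta$, so (a) follows. For (b), halving the labels of $D$ maps this event injectively into the desired subevent, and multiplies measure by $2^{-|D|}$.
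\end{proof}

\paragraph{Rich sets.}
A \emph{petal} of a nonempty set $T$ is a nonempty set $Y$, disjoint from $T$, such that $T\cup Y$ is a circuit. Put $K_j=m^{8rj}$. Call $T$ \emph{$j$-rich} if it has $K_j$ pairwise disjoint petals of size $j$. Let $N[T]$ consist of $T$ and its neighbors. The pair $(T,j)$ is \emph{critical} if $T$ is $j$-rich and no subset of $N[T]$ is $j'$-rich for any $j'<j$. Whether a pair is critical depends only on the outcome.

Suppose $\deg_{G(\theta,1)}(z)>m^A$. Then $z$ lies in more than $m^A/r^2\ge r!\,K_{r-1}^r$ circuits of one size. By the sunflower lemma, some set $T\ni z$ is $j$-rich, where $1\le j\le r-1$. This set lies within distance one of $z$. While $(T,j)$ is not critical, replace $T$ by a subset of $N[T]$ that is rich for a smaller value of $j$. There are at most $r-2$ replacements. We end with a critical pair $(T_z,j_z)$ such that $T_z$ lies within distance $r-1$ of $z$.

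By the assumption on degrees, there are at most $r(m^{2A}+1)^{r^2}\le2^m$ possibilities for this pair. Fix one possibility for every $z\in Z$. Let $Z'$ be the larger of the sets $\{z\mid j_z=1\}$ and $\{z\mid j_z\ge2\}$. Let $\mathcal A$ be the event that $(T_z,j_z)$ is critical for all $z\in Z'$. We will show that
\begin{equation}\label{goal}
\Pr[\mathcal A]\le2^{-m^3|Z'|}.
\end{equation}
A union bound then proves the lemma, since $2^{m|Z|}\,2^{-m^3|Z|/2}\le2^{-m^2|Z|}$.

The ball of radius $r$ around $z$ is its \emph{region}. It contains $N[T_z]$, and hence all petals of $T_z$. Distinct regions are disjoint and nonadjacent, so a circuit meets at most one of them.

\paragraph{Case 1: $j_z=1$ for all $z\in Z'$.}
Condition on an outcome $(J,U)$ in $\mathcal A$. Choose $K_1$ singleton petals $\{y\}$ of each $T_z$, and for each of them an edge $e_y$ with $e_y\setminus J=T_z\cup\{y\}$. These $K_1|Z'|$ vertices $y$ are distinct. Call $y$ \emph{exposed} if all labels in $e_y\cap J$ are at most $\theta/2$. By Lemma~\ref{earlier}(b), the expected fraction of exposed vertices is at least $2^{-r}$. So with conditional probability at least $2^{-r-1}$, there are at least $b=2^{-r-1}K_1|Z'|$ exposed vertices.

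For a time $s$, let $X_s$ be the set of vertices $y\in V(s,1]$ such that $\{y\}$ is $s$-free but $T_z\cup\{y\}$ is not $s$-free for some $z\in Z'$. This set is determined by the labels up to time $s$. An exposed vertex belongs to $X_s$ for all $s\in[\theta/2,\theta]$. Moreover, on $\mathcal A$, no vertex arrives by time $\theta$ while it belongs to the current set $X_s$. Such a vertex would be accepted, and then some $T_z$ would not be $\theta$-free, although it is a proper subset of a circuit.

Reveal the labels in increasing order. At time $s$, members of $X_s$ arrive at total rate $|X_s|/(1-s)\ge|X_s|$. So the probability that $|X_s|\ge b$ throughout $[\theta/2,\theta]$ and no member arrives in this interval is at most $\exp(-b\theta/2)$. Therefore
\[
\Pr[\mathcal A]\le2^{r+1}\exp\big(-2^{-r-2}\theta m^{8r}|Z'|\big),
\]
which implies \eqref{goal}.

\paragraph{Case 2: $j_z\ge2$ for all $z\in Z'$.}
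We will move parts of many petals before time $\theta$, and show that there are far more ways to do this than to undo it. Put $\ell=m^3$ and $Q=m^{4r}$. A set of size at most $r(\ell+1)$ has at most $Q$ subsets of size less than $r$.

Fix an outcome $(J,U)$ in $\mathcal A$ and a vertex $z\in Z'$, and write $(T,j)=(T_z,j_z)$. By a fixed rule depending only on the outcome, choose disjoint petals $Y_1,\dots,Y_{K_j}$ of $T$ of size $j$, and vertices $y_i\in Y_i$. Let $Y_i^-=Y_i\setminus\{y_i\}$. For a sequence $(i_1,\dots,i_\ell)\in[K_j]^\ell$, put $S_z=\bigcup_sY^-_{i_s}$. Call the sequence \emph{clean} if its entries are distinct and, for every $s$, the only circuit contained in $T\cup S_z\cup\{y_{i_s}\}$ is $T\cup Y_{i_s}$.

\emph{At least half of all sequences are clean.} Suppose the entries are distinct, but $T\cup S_z\cup\{y_{i_s}\}$ contains another circuit $f$. No circuit contains a different one, so $f$ meets $Y^-_{i_t}$ for some $t\ne s$. The set $T'=f\setminus Y^-_{i_t}$ is nonempty, and $f\cap Y^-_{i_t}$ is a petal of $T'$ of size less than $j$. Also
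\[
T'\subseteq T\cup\bigcup_{t'\ne t}Y_{i_{t'}}\subseteq N[T].
\]
Given the entries other than $i_t$, there are at most $Q$ choices for $T'$. By criticality and the disjointness of the $Y_i$, each choice leaves at most $rK_{j-1}$ values for $i_t$. Hence the fraction of sequences that are not clean is at most $\ell(\ell+rQK_{j-1})/K_j\le1/2$.

\emph{The move.} Choose a clean sequence for every $z\in Z'$, and let $S=\bigcup_zS_z$. No set $S_z$ contains a circuit, and the regions are nonadjacent. So $J\cup S$ is independent. By Lemma~\ref{earlier}(a), the outcome $(J',U')=(J\cup S,U\setminus S)$ satisfies
\begin{equation}\label{move}
\Pr[J',U']\ge\theta^{r\ell|Z'|}\Pr[J,U].
\end{equation}

\emph{Undoing the move.} We bound the number of ways in which a given pair $(J',U')$ can arise. Assume that it arises in at least one way. For $z\in Z'$, define
\[
P_z=\{y\in U'\setminus T_z\mid J'\cup\{y\}\text{ is independent and }J'\cup T_z\cup\{y\}\text{ is not}\}.
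\]
This set depends only on $(J',U')$. By cleanness, it contains all the vertices $y_{i_s}$ chosen for $z$.

If $y\in P_z$, then $S\cup T_z\cup\{y\}$ contains a circuit $f$ of the original outcome. This circuit meets $T_z$ because $J'\cup\{y\}$ is independent, and so it lies in the region of $z$. It contains $y$ because $T_z\cup S_z$ contains no circuit. Thus $\{y\}$ is a petal of a subset of $T_z\cup S_z\subseteq N[T_z]$. No such subset is $1$-rich, so $|P_z|\le QK_1\le QK_{j_z-1}$.

Given $y_{i_s}$, let $e$ be the first edge, in a fixed order, that is contained in $J'\cup T_z\cup\{y_{i_s}\}$. The set $e\setminus J$ contains a circuit of the original outcome. By cleanness and the separation of the regions, this circuit is $T_z\cup Y_{i_s}$. So $Y^-_{i_s}$ is one of at most $2^r$ subsets of $e$.

The vertices $y_{i_s}$ and the sets $Y^-_{i_s}$ determine $S$, hence $(J,U)$, and hence the sequences. Therefore $(J',U')$ arises in at most $\prod_z(2^rQK_{j_z-1})^\ell$ ways. Summing \eqref{move} over all outcomes in $\mathcal A$ and all choices of clean sequences gives
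\[
\Pr[\mathcal A]\;\theta^{r\ell|Z'|}\prod_{z\in Z'}\frac{K_{j_z}^\ell}{2}\le\prod_{z\in Z'}\big(2^rQK_{j_z-1}\big)^\ell .
\]
Since $2^rQ\theta^{-r}m^{-8r}\le1/4$, we conclude that $\Pr[\mathcal A]\le(2\cdot4^{-\ell})^{|Z'|}\le2^{-\ell|Z'|}$. This is \eqref{goal}.\qed

\subsection{Proofs of Corollaries~\ref{lca} and~\ref{apps}}\label{app-cor}
\begin{proof}[Proof of Corollary~\ref{lca}]
We use limited independence as in \cite{ARVX,RV}. Identify $V$ with $[n]$, and assume $\Delta\le n^r$. Let $k=2\log n+1$ and $Q=\lceil\Delta^\alpha k\rceil$. Let $D$ be the smallest power of two that is at least $\max(n^4,1/(\varepsilon t_0))$. Round each label up to a multiple of $1/D$, and break ties by vertex number. Rounding preserves the windows. Except with probability $\binom n2/D\le1/(2n^2)$, it also preserves the order. The algorithm uses labels only through their windows and their order. So with independent rounded labels, a given query exceeds $Q$ probes with probability at most $1/n^2$.

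Abort every query that is about to exceed $Q$ probes. Whether a query aborts is decided by adaptively reading at most $Q$ labels, so its probability is the same for $Q$-wise independent labels. A random polynomial of degree less than $Q$ over the field with $D$ elements provides such labels from $Q\log D=\poly(\Delta)\log^2n$ bits. With probability at least $1-1/n$, no query aborts. In that case all answers agree with the greedy MIS of the resulting order.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{apps}]
For (i), take the sets as vertices. For each element, form the edge consisting of the sets that contain it. The complement of an MIS of this hypergraph is a minimal set cover.

For (ii), take the edges (or the vertices) of the graph as vertices, and the edge sets (or the vertex sets) of the copies of $F$ as hyperedges. The rank is constant. Since $F$ is connected, the degree is $\poly(\Delta)$, and a probe to the hypergraph can be simulated by $\poly(\Delta)$ probes to the graph. Corollary~\ref{lca} applies in both cases.
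\end{proof}

\end{document}
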